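\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\Db{\mathrm D^b}\def\D{\mathrm D}\def\Kn{K_{\mathrm{num}}}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\rk}{rk}
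\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Fl}{Fl}

\begin{document}

\title[A Fujita-type theorem for stability conditions]{A Fujita-Type Existence Theorem for Stability Conditions, and a Uniform Volume Threshold for Calabi--Yau Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that large volume Bridgeland stability conditions exist above a threshold that depends only on the dimension. If $L$ is ample on a smooth projective $n$-fold $X$, then $-\int e^{-B-i\omega}\ch$ is the central charge of a geometric stability condition for every $B$ and every $\omega$ with $\omega-C(n)(K_X+(n+2)L)$ nef. The same holds with a Todd or Gamma class correction. In particular, one constant works for all polarized Calabi--Yau $n$-folds. The proof has three steps:

1. We show that a stability condition can be induced along a functor that satisfies the usual exactness condition only up to a small error in the phases.

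2. In positive characteristic, we apply this to a high Frobenius pull-back followed by a finite projection to $\P^n$.

3. We lift the result to characteristic zero.

The first step also gives a uniform threshold for Calabi--Yau and Fano varieties with klt singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we construct stability conditions with a prescribed central charge over a translate of the whole complexified ample cone of any smooth complex projective variety $X$. The translation is a fixed multiple of the adjoint class that appears in Fujita's conjecture.

Let $n=\dim X$. Fix a polynomial $\Gamma\in\C[c_1,\dots,c_n]$ with constant term $1$, and write $\Gamma_X$ for its value on the Chern classes of $X$. The main examples are $1$, $\sqrt{\td_X}$ and the Gamma class. For $\omega,B\in\NS(X)_\R$, set
\[
Z^\Gamma_{\omega,B}(E)=-\int_Xe^{-B-i\omega}\ch(E)\,\Gamma_X .
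\]

\subsection*{The large volume threshold}
Bayer, Macr\`i and Toda \cite{BMT} proposed $Z^1_{\omega,B}$, for ample $\omega$, as the central charge of a stability condition. Bayer, Macr\`i and Stellari \cite{BMS} confirmed this for abelian threefolds and their \'etale Calabi--Yau quotients, with $\omega$ on a rational ray. They asked for the higher-dimensional picture, and for a substitute for the multiplication maps on which their proof rests.

Li \cite{Li} has since shown that every smooth projective variety has stability conditions. They are restricted from a projective embedding. Their central charge depends on that embedding, and so does the volume at which they start to exist. Our first result removes both dependences.

A stability condition is \emph{geometric} if all skyscraper sheaves are stable of phase one. It has \emph{full support} if it satisfies the support property with respect to the numerical Grothendieck group $\Kn(X)$.

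\begin{Thm}\label{thm:main}
There is a constant $C=C(n,\Gamma)$ with the following property. Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be an ample line bundle, and let $\omega,B\in\NS(X)_\R$. If
\[
\omega-C\bigl(K_X+(n+2)L\bigr)
\]
is nef, then $Z^\Gamma_{\omega,B}$ is the central charge of a geometric stability condition on $\Db(X)$ with full support.
\end{Thm}

\begin{Cor}\label{cor:CY}
There is a constant $\alpha_0=\alpha_0(n,\Gamma)$ such that this conclusion holds for every $n$-fold with $K_X\equiv0$, every $B$, and every $\omega$ for which $\omega-\alpha_0L$ is nef for some ample line bundle $L$.
\end{Cor}

Polarized Calabi--Yau $n$-folds do not form a bounded family. The constant $\alpha_0$ is nevertheless independent of $L^n$, of the Picard rank and of the complex structure.

\subsection*{A numerical criterion}
We deduce Theorem \ref{thm:main} from a statement that involves no integral polarization. For a vector bundle $V$ and $\Theta\in\NS(X)_\R$, the twisted bundle $V\langle\Theta\rangle$ is nef if $\cO(1)+\pi^*\Theta$ is nef on the bundle $\pi\colon\P(V)\to X$ of rank one quotients. We write $\ch^B=e^{-B}\ch$.

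\begin{Thm}\label{thm:criterion}
There are constants $\epsilon,C_1>0$, depending only on $n$ and $\Gamma$, with the following property. Let $X$ be a smooth complex projective $n$-fold, and let $\omega$ be a real ample class such that $\Omega_X\langle\epsilon\omega\rangle$ and $T_X\langle\epsilon\omega\rangle$ are nef. Then for every $B\in\NS(X)_\R$ there is a stability condition with central charge $Z^\Gamma_{\omega,B}$ and full support, whose semistable objects satisfy
\begin{equation}\label{eq:BG}
\bigl|\omega^j\ch^B_{n-j}(E)\bigr|\le C_1\bigl|Z^\Gamma_{\omega,B}(E)\bigr|\qquad\text{for }0\le j\le n .
\end{equation}
If $\epsilon\omega-H$ is nef for some ample line bundle $H$, it can be chosen geometric.
\end{Thm}

Inequality \eqref{eq:BG} is of Bogomolov--Gieseker type and involves the Chern character in all degrees. The hypothesis holds for every ample $\omega$ on an \'etale quotient of an abelian variety of any dimension.

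\subsection*{Singular varieties}
Along the ray of a polarization, the threshold stays uniform on singular varieties.

\begin{Thm}\label{thm:singular}
There is a constant $\alpha_1=\alpha_1(n)$ with the following property. Let $X$ be a complex projective $n$-fold with klt singularities, and let $L$ be an ample line bundle with $L-K_X$ nef and big. Write $P_E(t)=\chi(E\otimes L^t)$ for the Hilbert polynomial. Then for all $\alpha\ge\alpha_1$ and $\beta\in\R$, the map $E\mapsto-P_E(-\beta-i\alpha)$ is the central charge of a stability condition on $\Db(\Coh X)$. It satisfies the support property with respect to the lattice of Hilbert polynomials.
\end{Thm}

\subsection*{Approach}
\subsubsection*{Projecting to $\P^n$}
For uniform constants, the target should depend only on $n$. We therefore use a finite map $f\colon X\to\P^n$. Polishchuk's criterion \cite{Pol} induces a stability condition along $f_*$ if tensoring with $f_*\cO_X$ does not lower phases. This fails, because $f_*\cO_X$ has negative degree. At large volume, however, phases drop only slightly, and Theorem \ref{thm:induce} shows that this is enough.

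\subsubsection*{Frobenius}
Real classes $\omega$ and $B$ can be far from any line bundle. In characteristic $p$, a high power of Frobenius multiplies them by $q=p^e$, and rounding then causes a relative error $O(1/q)$. Thus Frobenius takes the place of the multiplication maps in \cite{BMS}. Its effect on phases is governed by truncated symmetric powers of $\Omega_X$, whose regularity we bound using the Steinberg module.

\subsubsection*{The central charge}
We must compare the induced central charge with $Z^\Gamma_{\omega,B}$, without any bound on the Chern numbers of $X$. We show that tensoring with a vector bundle of bounded rank and regularity approximately multiplies the central charge by the rank. This follows from a bound on phases and hypercontractivity on the discrete cube.

\subsection*{Open questions}
The results stop short in several respects. We do not treat non-projective K\"ahler manifolds, where no Frobenius is available. We do not show that the stability conditions for different $(\omega,B)$ form a single continuous family, and we do not describe a connected component as \cite{BMS} does. Our constants are far too large to give Fujita's very ampleness conjecture.

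\subsection*{Related work}
Our input is the family of stability conditions on $\P^n$ constructed by Li \cite{Li} from Liu's product construction \cite{Liu}. Li, Liu, Liu, Macr\`i, Perry, Stellari and Zhao \cite{LLL} extend it to arbitrary fields and to projective families, with a threshold depending on the Hilbert polynomial. They also prove a mass-Hom bound, and Cheng \cite{Che} observed that this gives full support. We use his observation.

For threefolds, Cheng and Feyzbakhsh \cite{CF} prove a weak form of the Bayer--Macr\`i--Toda conjecture. The published result closest to Theorem \ref{thm:main} is \cite{OAI}. It realizes the charges with $\Gamma_X=1$ and $\sqrt{\td_X}$ on a given threefold with trivial canonical bundle, with one threshold on an open set of twists and ample directions.

Li, Liu, Perry and Zhao \cite{LLPZ} prove an inequality for $\ch_3$ with a constant depending on the polarized variety. The idea of combining Li's stability conditions with Frobenius and Sun's filtration \cite{Sun} is theirs.

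Appendix \ref{app} combines ideas from \cite{Pol} and from the proof of the deformation theorem in \cite{Bri}. Section \ref{sec:lift} is a version of Langton's argument \cite{Lan}, which was adapted to stability conditions in \cite{AP,BLM}.

\subsection*{Plan of the paper}
Appendix \ref{app} contains the inducing theorem and depends only on the review in Section \ref{sec:review}. Section \ref{sec:tensor} studies tensor products and proves Theorem \ref{thm:singular}. Section \ref{sec:frob} bounds the regularity of Frobenius pull-backs. Section \ref{sec:charp} gives the construction in positive characteristic, and Section \ref{sec:lift} proves Theorems \ref{thm:criterion} and \ref{thm:main}.

\section{Review: stability conditions on projective space}\label{sec:review}

We follow \cite{Bri} and \cite[Appendix A]{BMS}. A stability condition $\sigma=(Z,\cP)$ always satisfies the support property $\|v(E)\|\le\mathrm{const}\cdot|Z(E)|$ for semistable $E$, where $v$ is the class map to a lattice of finite rank.

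We write $\phi^+(G)$ and $\phi^-(G)$ for the largest and smallest phase of a Harder--Narasimhan (HN) factor of $G\ne0$. Their difference is the \emph{width} of $G$. The \emph{mass} $m(G)$ is the sum of $|Z|$ over the HN factors. It is subadditive in exact triangles \cite[Proposition 3.3]{Ike}. If $G$ has width at most $\frac12$, then $m(G)\le\sqrt2\,|Z(G)|$.

Throughout, $k$ is an algebraically closed field.

\begin{Thm}[\cite{Li,LLL,CF,Che}]\label{thm:Pn}
For every $a>0$ there is a stability condition $\sigma_a=(Z_a,\cP)$ on $\Db(\P^n_k)$ with full support and central charge $Z_a=-\int e^{-iah}\ch$, where $h$ is the hyperplane class. It has the following properties.
\begin{enumerate}
\item Skyscraper sheaves are stable of phase one.
\item For each $A\in\Db(\P^n_k)$ there is a constant $C_A$ with $\dim\Hom(A,G)\le C_A\,m(G)$ for all $G$.
\item Tensoring with $\cO(1)$ changes $\phi^+$ and $\phi^-$ by at most $\delta_a:=n/(\pi a)$.
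\end{enumerate}
\end{Thm}

Existence and (a) are \cite[Theorem 5.6]{LLL}, and (b) is \cite[Theorem 7.5]{LLL}. For (c), see \cite[Theorem 2.4]{CF} and \cite[Proposition 4.3 and Remark 4.4]{Che}. All we need about $\delta_a$ is that it tends to zero and does not depend on $k$.

We will always take $a$ to be an integer with $(n+1)\delta_a\le\frac1{100}$.

\begin{Lem}\label{lem:basic}
\begin{enumerate}
\item There is an integer $b$ with $\cP[0,2]\subset\D^{[-b,b]}(\P^n)$ and $\Coh(\P^n)\subset\cP[-b,b]$.
\item The heart $\cP(\psi,\psi+1]$ is noetherian for a dense set of $\psi\in\R$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $G\in\cP[0,2]$ and $-n\le t\le0$, comparison of phases and Serre duality confine $H^*(G(t))$ to a fixed range of degrees. Beilinson's spectral sequence gives the first inclusion. By Beilinson's resolution, every sheaf is an iterated extension of objects $\cO(t)[j]$ with $-n\le t\le0$ and $|j|\le n$. This gives the second.

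For (b), take $\tan(\pi\psi)\in\Q$. Then $\Im(e^{-i\pi\psi}Z_a)$ has discrete image, so it is eventually constant along any chain of surjections. From that point on, the kernels form an increasing chain of subobjects of a fixed object of $\cP(\psi+1)$, and this category has finite length.
\end{proof}

\section{Tensoring with vector bundles}\label{sec:tensor}

In this section, $Y$ is a smooth projective $n$-fold over $k$ and $f\colon Y\to\P^n$ is finite. We put $L=f^*\cO(1)$ and assume that $H^i(Y,L^j)=0$ for all $i,j\ge1$. The case $f=\mathrm{id}$ is allowed. Regularity means Castelnuovo--Mumford regularity with respect to $L$, so $\cO_Y$ is $(n+1)$-regular. The phases, width, mass and central charge $Z_a$ of $G\in\Db(Y)$ are by definition those of $f_*G$.

\subsection*{Phases}
Let $V$ be an $m$-regular vector bundle. By Mumford's theorem, $V\otimes L^m$ is globally generated, and $H^0(V\otimes L^m)\otimes H^0(L^j)\to H^0(V\otimes L^{m+j})$ is surjective for $j\ge0$. So the kernel of its evaluation map is $(n+1)$-regular. Iterating, as in \cite{Ara}, we get for each $N$ an exact sequence of vector bundles
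\begin{equation}\label{eq:res}
0\to V_N\to P_{N-1}\to\dots\to P_0\to V\to0,
\end{equation}
where $P_i$ is a direct sum of copies of $L^{-m-i(n+1)}$.

\begin{Lem}\label{lem:phase}
If $V$ is an $m$-regular vector bundle with $m\ge0$, then
\[
\phi^-(G\otimes V)\ge\phi^-(G)-m\delta_a\quad\text{and}\quad\phi^+(G\otimes V^\vee)\le\phi^+(G)+m\delta_a .
\]
\end{Lem}

\begin{proof}
By \eqref{eq:res}, $G\otimes V$ is an iterated extension of the $G\otimes P_i[i]$ and of $G\otimes V_N[N]$. We have
\[
\phi^-(G\otimes P_i[i])\ge\phi^-(G)+i-(m+i(n+1))\delta_a\ge\phi^-(G)-m\delta_a .
\]
By Lemma \ref{lem:basic}, $\phi^-(G\otimes V_N[N])$ tends to infinity with $N$. The second inequality follows in the same way from the dual sequence.
\end{proof}

\subsection*{Central charges}

\begin{Prop}\label{prop:charge}
Given $r\ge1$, $m\ge n+1$ and $\eta>0$, there is a constant $a_0=a_0(n,r,m,\eta)$ with the following property. Assume that $a\ge a_0$, and that the characteristic of $k$ is zero or larger than $nr$. Let $V$ be a vector bundle of rank at most $r$ such that $V$ and $V^\vee$ are $m$-regular. Then every $G$ of width at most $\frac14$ satisfies
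\[
\bigl|Z_a(G\otimes V)-\rk(V)Z_a(G)\bigr|\le\eta\,|Z_a(G)| .
\]
\end{Prop}

\begin{proof}
Replacing $V$ by $V^{\oplus n}$, we may assume that its rank $\rho$ satisfies $n\le\rho\le nr$. Put $U_+=V\otimes L^{-m}$. Its dual is globally generated, hence generated by $2\rho\ge\rho+n$ general sections. This gives an exact sequence of vector bundles
\[
0\to U_+\to\cO_Y^{\oplus2\rho}\to U_-\to0 .
\]
The bundles $U_+$, $U_+^\vee$ and $U_-$ are $m'$-regular for $m'=2m+n+1$. Since $\rho!$ is invertible in $k$, the bundle $U_-^\vee=\Lambda^{\rho-1}U_-\otimes\det U_+$ is a direct summand of $U_-^{\otimes(\rho-1)}\otimes U_+^{\otimes\rho}$. By Lemma \ref{lem:phase}, tensoring with $U_+$ or $U_-$ therefore lowers $\phi^-$ and raises $\phi^+$ by at most $2\rho m'\delta_a$.

In $K(Y)_\Q$, write $[U_\pm]=\rho(1\pm\gamma)$. The class $\gamma$ has rank zero, so $\gamma^{n+1}=0$. Let $G'$ have width at most $\frac13$, and fix an integer $N$. Define a function on $\{\pm1\}^N$ by
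\[
g(s)=\rho^{-N}Z_a\bigl(G'\otimes U_{s_1}\otimes\dots\otimes U_{s_N}\bigr)=Z_a\Bigl([G']\prod_{j=1}^N(1+s_j\gamma)\Bigr).
\]
This is a multilinear polynomial of degree at most $n$. Its mean is $Z_a(G')$, and the coefficient of each $s_j$ is $Z_a([G']\gamma)$.

Suppose that $4N\rho m'\delta_a\le\frac16$. Then all values of $g$ lie in one sector of angle $\pi/2$. Hence $\|g\|_1\le\sqrt2\,|Z_a(G')|$ for the uniform probability measure. A real polynomial $u$ of degree at most $n$ on the cube satisfies $\|u\|_2\le e^n\|u\|_1$, whatever the value of $N$ \cite[Theorem 9.22]{OD}. Applying this to $\Re g$ and $\Im g$, and using Parseval's identity, we get
\[
\sqrt N\,\bigl|Z_a([G']\gamma)\bigr|\le\|g\|_2\le2e^n\|g\|_1\le3e^n|Z_a(G')| .
\]
In other words,
\begin{equation}\label{eq:ratio}
\Bigl|\frac{Z_a(G'\otimes V\otimes L^{-m})}{\rk(V)\,Z_a(G')}-1\Bigr|\le\frac{3e^n}{\sqrt N}.
\end{equation}

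For large $a$, the object $G'=G\otimes L^m$ has width at most $\frac13$. Apply \eqref{eq:ratio} to it, once for $V$ and once for the trivial bundle. The claim follows by choosing first $N$ and then $a_0$ large.
\end{proof}

\begin{Lem}\label{lem:mass}
Assume that $a\ge a_0(n,1,2n+1,1)$, and that the characteristic is zero or larger than $n$. Let $G\in\Db(Y)$ have width at most $\frac14$.
\begin{enumerate}
\item For a fixed norm on $\Kn(Y)_\R$, we have $\|[G]\|\le C'|Z_a(G)|$, with $C'$ independent of $G$.
\item If the support of $G$ has dimension $d$, then each $d$-dimensional cohomology sheaf of $G$ has degree at most $2^{d+2}|Z_a(G)|$ with respect to $L$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a), it suffices to bound $|\chi(G\otimes V)|$ for each fixed vector bundle $V$. After a shift, $G\in\D^{[-b,b]}(Y)$, so $H^j(G\otimes V)$ vanishes unless $|j|\le b+n$. Take $N>2(b+n)$ in \eqref{eq:res}. Then $G\otimes V_N[N]$ has no cohomology in this range, and
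\[
h^j(G\otimes V)\le\sum_{i<N}h^{j+i}(G\otimes P_i).
\]
Theorem \ref{thm:Pn}(b) bounds the right side by a multiple of $m(G)\le\sqrt2\,|Z_a(G)|$.

For (b), take the derived tensor product of $f_*G$ with the structure sheaf of a general linear subspace of codimension $d$. Its cohomology sheaves are the restrictions of those of $f_*G$. Their lengths are the degrees in question. By Theorem \ref{thm:Pn}(a), the sum of these lengths is the mass of the tensor product. The Koszul resolution bounds this mass by $\sum_j\binom dj\,m(G\otimes L^{-j})$. Each $G\otimes L^{-j}$ has width at most $\frac12$, so Proposition \ref{prop:charge} gives $m(G\otimes L^{-j})\le2\sqrt2\,|Z_a(G)|$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:singular}}
By \cite{Kol}, there is an integer $l=l(n)$ such that $L^l$ is globally generated. Choose a finite map $f\colon X\to\P^n$ with $f^*\cO(1)=L^l$. Since $X$ is Cohen--Macaulay, $f_*\cO_X$ is locally free. It is $(n+1)$-regular by Kawamata--Viehweg vanishing.

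We apply Theorem \ref{thm:induce} with $\Phi=f_*$, $\Psi=f^*$ and $v(E)=[f_*E]$. We have $\Phi\Psi G=G\otimes f_*\cO_X$, so condition (i) follows from Lemma \ref{lem:phase} on $\P^n$.

After tensoring with a power of $L$, we may assume $|\beta|\le1$. Let $a$ be an integer nearest to $\alpha/l$, and write $(\beta+i\alpha)/l=ia+\zeta$, with $|\zeta|\le2$. Then
\[
-P_E(-\beta-i\alpha)=-\int_{\P^n}e^{-iah}\ch(f_*E)\,e^{-\zeta h}\td_{\P^n}.
\]
We can write $e^{-\zeta h}\td_{\P^n}=\sum_{j=0}^n\lambda_je^{-jh}$, where $\sum\lambda_j=1$ and the $\lambda_j$ are bounded in terms of $n$. Proposition \ref{prop:charge} on $\P^n$ now gives the first inequality of condition (ii), once $a$ is large in terms of $n$. The second follows from the support property of $\sigma_a$. \qed

\section{Regularity of Frobenius pull-backs}\label{sec:frob}

Let $X$ be a smooth projective $n$-fold over $k$, now of characteristic $p>0$. For $q=p^e$, let $F$ be the $e$-th power of the absolute Frobenius. We write $\Omega=\Omega_X$, and $K=\det\Omega$ for the canonical line bundle.

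The fibre product $X\times_{F,X,F}X$ is a thickening of the diagonal. The graded pieces of its structure sheaf, for the powers of the ideal of the diagonal, are the vector bundles
\[
\mathsf T^l=\Sym^l\Omega\big/\bigl(F^*\Omega\cdot\Sym^{l-q}\Omega\bigr),\qquad0\le l\le n(q-1).
\]
By flat base change, $F^*F_*G$ is an iterated extension of the objects $G\otimes\mathsf T^l$, for every $G\in\Db(X)$. This is the canonical filtration of \cite{Sun}.

\begin{Def}
A class $\Theta\in\NS(X)_\R$ \emph{controls} $X$ if $\Lambda^j\Omega\langle j\Theta\rangle$ and $\Lambda^jT_X\langle j\Theta\rangle$ are nef for $1\le j\le n$. A \emph{standard bundle} is a bundle $\Lambda^{j_1}\Omega\otimes\dots\otimes\Lambda^{j_n}\Omega$ with $0\le j_i\le n$.
\end{Def}

The case $j=n$ shows that a controlling class is nef.

\begin{Prop}\label{prop:vanish}
Let $\Theta$ control $X$, and put $c=4n^4$. Let $N_q$ be line bundles with $N_q/q\to\nu$ in $\NS(X)_\R$, where $\nu-c\Theta$ is ample. Then for $q\gg0$ we have $H^i(X,V\otimes N_q)=0$ for all $i>0$ and all of the following bundles $V$:
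\begin{enumerate}
\item $F^*W$ and $F^*W^\vee$, for $W$ standard;
\item $\mathsf T^l\otimes K^{1-q}$, for any $l$.
\end{enumerate}
\end{Prop}

\subsection*{Line bundles on the flag bundle}
Let $\pi\colon\Fl\to X$ be the full flag bundle of $\Omega$. A dominant weight $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ defines a line bundle $\cL_\lambda$ on $\Fl$. By Kempf's vanishing theorem, $R\pi_*\cL_\lambda$ is a vector bundle $\nabla_\lambda$ in degree zero. For instance, $\Lambda^j\Omega=\nabla_{(1^j,0^{n-j})}$.

Put $|\lambda|=\sum|\lambda_i|$. Then
\begin{equation}\label{eq:nef}
\cL_\lambda+|\lambda|\,\pi^*\Theta\quad\text{is nef.}
\end{equation}
Indeed, $\lambda$ is a sum of weights $(1^j,0^{n-j})$ and $(0^{n-j},(-1)^j)$ whose norms add up to $|\lambda|$. The corresponding line bundles are quotients of $\pi^*\Lambda^j\Omega$ and $\pi^*\Lambda^jT_X$.

Let $\varrho=(n-1,\dots,1,0)$, and let $S=\nabla_{(q-1)\varrho}$ be the bundle associated to the Steinberg module. We use its self-duality and the Andersen--Haboush identity \cite[II.3.18--3.19]{Jan}:
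\begin{equation}\label{eq:St}
S^\vee\cong S\otimes K^{-(q-1)(n-1)},\qquad F^*\nabla_\lambda\otimes S\cong\nabla_{q\lambda+(q-1)\varrho}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
The Koszul complex is a left resolution of $\mathsf T^l$ by the bundles $F^*\Lambda^j\Omega\otimes\Sym^{l-jq}\Omega$. The dual of a standard bundle is a standard bundle tensored with $K^{-n}$. It therefore suffices to treat
\[
V=F^*W\otimes\Sym^l\Omega\otimes K^j,\qquad W\text{ standard},\quad0\le l\le nq,\quad|j|\le nq .
\]

Let $R=(S\otimes S^\vee)^{\otimes n}$. The evaluation map $R\to\cO_X$ is locally split, so the bar complex $\cdots\to R^{\otimes2}\to R\to\cO_X\to0$ is exact. Hence it is enough to show that $V\otimes R^{\otimes t}\otimes N_q$ has no higher cohomology for $1\le t\le n$.

Pair each of the $n$ factors of $F^*W$ with one copy of $S$. By \eqref{eq:St},
\[
V\otimes R^{\otimes t}\cong\Sym^l\Omega\otimes\nabla_{\mu_1}\otimes\dots\otimes\nabla_{\mu_s},\qquad s=2nt.
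\]
Here each $\mu_i-(q-1)\varrho$ is dominant, and $l+\sum|\mu_i|\le(n^4+2n^2+n)q\le cq$.

Let $\Pi$ be the fibre product over $X$ of $\P(\Omega)$ and $s$ copies of $\Fl$. Omitting pull-backs, we need the vanishing of the higher cohomology of the line bundle
\[
\cL=\cO(l)\otimes\cL_{\mu_1}\otimes\dots\otimes\cL_{\mu_s}\otimes N_q
\]
on $\Pi$. Fix a line bundle $A$ on $X$ such that $\cA=\cO(1)\otimes\cL_\varrho\otimes\dots\otimes\cL_\varrho\otimes A$ is ample. By Fujita's vanishing theorem \cite{Fuj}, there is an integer $m_0$ such that the tensor product of $\cA^{m_0}$ with any nef line bundle has no higher cohomology.

Suppose that $l\ge m_0$ and $q>m_0$. By \eqref{eq:nef}, the bundle $\cL\otimes\cA^{-m_0}$ is nef as soon as
\[
N_q-m_0A-(cq+sm_0|\varrho|)\Theta
\]
is nef. This holds for $q\gg0$, independently of $l$ and $j$. For each of the finitely many $l<m_0$, omit the factor $\P(\Omega)$ and argue in the same way, using Fujita's theorem for the fixed sheaf $\Sym^l\Omega$.
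\end{proof}

\section{Construction in positive characteristic}\label{sec:charp}

\subsection*{Statement of the result}

\begin{Thm}\label{thm:charp}
There are constants $\epsilon_0,C_1,p_0>0$, depending only on $n$ and $\Gamma$, with the following property. Let $X$ be a smooth projective $n$-fold over $k$, of characteristic $p>p_0$. Let $\omega,B\in\NS(X)_\R$, where $\omega$ is ample and $\epsilon_0\omega$ controls $X$. Then $Z=Z^\Gamma_{\omega,B}$ is the central charge of a stability condition with full support that satisfies \eqref{eq:BG}.

If $\epsilon_0\omega-H$ is nef for an ample line bundle $H$, we can also arrange that the stability condition is geometric, and that every semistable object with $|Z|\le2$ has finite support.
\end{Thm}

The proof occupies the rest of this section.

\subsection*{Choice of constants}
Consider the graded ring $\C[h,c_1,\dots,c_n]$ modulo elements of degree larger than $n$. It is generated by the nilpotent elements $e^{-h}-1$ and $\ch(\Lambda^j\Omega)-\binom nj$. So it is spanned by the classes $\ch(W)e^{-jh}$ with $W$ standard and $0\le j\le n$. Put $t(h)=\bigl((1-e^{-h})/h\bigr)^{n+1}$, and fix an identity
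\begin{equation}\label{eq:Gamma}
\Gamma/t(h)=\sum_i\lambda_i\ch(W_i)e^{-j_ih}.
\end{equation}
Its constant term gives $\sum\lambda_i\rk W_i=1$.

Let $r=2^{n^2}$, which bounds the rank of a standard bundle, and let $p_0=nr$. Choose $0<\eta\le1$ with $\eta\sum|\lambda_i|\le\frac1{200}$. Fix an integer $a\ge a_0(n,r,2n+1,\eta)$ that is large enough for Lemma \ref{lem:mass}. Finally, set $\epsilon_0=1/(100ca)$, with $c=4n^4$. None of these choices involves $X$ or $p$.

\subsection*{The functor}
On $X$, put $h=\omega/a$ and $\Theta=\epsilon_0\omega$, so that $c\Theta=h/100$. Choose line bundles $L_q$ and $M_q$ with
\[
L_q/q\to h,\qquad M_q/q\to-B .
\]
For $q\gg0$, Fujita's vanishing theorem shows that $L_q$ is very ample and that its positive powers have no higher cohomology. So $n+1$ general sections define a finite map $f\colon X\to\P^n$ to which Section \ref{sec:tensor} applies. Define
\[
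\Phi(E)=f_*(F^*E\otimes M_q),\qquad\Psi(G)=F_*(f^*G\otimes M_q^{-1}\otimes K^{1-q}).
\]
The functor $\Phi$ is t-exact and kills no nonzero object. Since $F^!=F^*(-)\otimes K^{1-q}$, the functor $\Psi$ is its left adjoint.

The object $\Phi\Psi G$ is an iterated extension of the objects $G\otimes f_*(\mathsf T^l\otimes K^{1-q})$. Apply Proposition \ref{prop:vanish} with $N_q=L_q^j$ for $1\le j\le n$. It shows that for $q\gg0$ all the bundles $f_*(\mathsf T^l\otimes K^{1-q})$ are $(n+1)$-regular. Lemma \ref{lem:phase} on $\P^n$ gives
\[
\phi^-(\Phi\Psi G)\ge\phi^-(G)-(n+1)\delta_a\ge\phi^-(G)-\tfrac1{100}.
\]
This is condition (i) of Theorem \ref{thm:induce}.

\subsection*{Comparing central charges}
Let $\mathsf N$ be the finite-dimensional complex algebra of numerical cycle classes generated by divisors and the Chern classes of $X$. For $E\in\Db(X)$, define a linear form on $\mathsf N$ by $\ell_E(\gamma)=-\int_X\ch(E)\gamma$.

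Frobenius multiplies $\ch_j$ by $q^j$. So for a standard bundle $W$ and a line bundle $N$, the Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{eq:GRR}
Z_a(F^*E\otimes M_q\otimes F^*W\otimes N)=q^n\,\ell_E\bigl(u_q\ch(W)e^{N/q}\bigr),
\end{equation}
where
\[
u_q=e^{(M_q-iaL_q)/q}\;t(L_q/q)\sum_jq^{-j}\td_j(X)\quad\longrightarrow\quad u:=e^{-B-i\omega}\,t(h).
\]
Now suppose that $\Phi E$ has width at most $\frac14$, and put $z=\ell_E(u_q)=q^{-n}Z_a(\Phi E)$.

\begin{Lem}\label{lem:norm}
For $q\gg0$ we have $\|\ell_E\|\le C''|z|$, with $C''$ independent of $q$ and $E$.
\end{Lem}

\begin{proof}
The classes $\ch(W)e^\nu$, with $W$ standard and $\nu$ in any given neighbourhood of $0\in\NS(X)_\R$, span $\mathsf N$. Choose a basis of this form with $\frac12h\pm\nu$ ample. For each basis element, choose line bundles $N_q$ with $N_q/q\to\nu$.

By Proposition \ref{prop:vanish}, the bundle $F^*W\otimes N_q$ and its dual are $(n+1)$-regular for $q\gg0$. Proposition \ref{prop:charge} and \eqref{eq:GRR} give
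\[
\bigl|\ell_E\bigl(u_q\ch(W)e^{N_q/q}\bigr)\bigr|\le(r+1)|z|.
\]
Since $u$ is invertible, the arguments of $\ell_E$ here converge to a basis of $\mathsf N$.
\end{proof}

Next apply Proposition \ref{prop:charge} to $F^*W\otimes L_q^{-j}$ with $0\le j\le n$. This bundle and its dual are $(2n+1)$-regular for $q\gg0$. Lemma \ref{lem:norm} lets us replace the argument of $\ell_E$ in \eqref{eq:GRR} by its limit. We obtain
\begin{equation}\label{eq:key}
\bigl|\ell_E\bigl(u\ch(W)e^{-jh}\bigr)-\rk(W)\,z\bigr|\le2\eta\,|z|
\end{equation}
for all $q$ beyond a bound that is independent of $E$. The constant $C''$ depends on $X$, but it affects only this bound. From now on we fix such a $q$.

By \eqref{eq:Gamma}, we have $Z(E)=\sum\lambda_i\,\ell_E(u\ch(W_i)e^{-j_ih})$. Hence
\begin{equation}\label{eq:close}
|Z(E)-z|\le\tfrac1{100}|z| .
\end{equation}
The map $E\mapsto F^*E\otimes M_q$ induces an automorphism of $\Kn(X)_\R$. So Lemma \ref{lem:mass}(a) bounds $\|[E]\|$ by a multiple of $|Z(E)|$. This proves condition (ii) of Theorem \ref{thm:induce} for the central charge $q^nZ$.

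After rescaling, we obtain a stability condition $\tau$ with central charge $Z$ and full support. The estimates above apply to all $\tau$-semistable objects.

The class $\omega^je^{-B}=u\cdot(ah)^je^{iah}/t(h)$ is a linear combination of $u,ue^{-h},\dots,ue^{-nh}$, with coefficients depending only on $n$ and $a$. Thus \eqref{eq:key} and \eqref{eq:close} give \eqref{eq:BG}.

\subsection*{Skyscraper sheaves}
Assume that $\epsilon_0\omega-H$ is nef. Then $h-400H$ is nef, and we may take $q$ so large that $L_q/q-100H$ is nef.

Let $E$ be $\tau$-semistable with support of dimension $d\ge1$, and let $S$ be a $d$-dimensional component of the support. Some cohomology sheaf of $F^*E\otimes M_q$ has length at least $q^{n-d}$ at the generic point of $S$. Its degree is therefore at least $q^{n-d}(L_q^d\cdot S)\ge100^dq^n$. Lemma \ref{lem:mass}(b) gives $|z|\ge100^d/2^{d+2}>12$, and so $|Z(E)|>2$.

The sheaf $\Phi(\cO_x)$ has finite length, so it is semistable of phase one. By Theorem \ref{thm:induce}, the $\tau$-stable factors of $\cO_x$ have phases within $\frac1{10}$ of $1$. Their central charges add up to $-1$, so each has absolute value less than $2$. Thus each factor has finite support, and its central charge is a negative integer. There can be only one factor. This completes the proof of Theorem \ref{thm:charp}. \qed

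\section{Lifting to characteristic zero}\label{sec:lift}

Let $R$ be a complete discrete valuation ring with residue field $k$, and with fraction field $\kappa$ of characteristic zero. Let $\cX$ be smooth and projective over $R$.

A \emph{model} of $E\in\Db(X_{\bar\kappa})$ is a perfect complex $\cE$ on $\cX_{R'}$ with $\cE_{\bar\kappa}\cong E$, where $R'$ is the integral closure of $R$ in a finite extension of $\kappa$. Models exist because $\cX_{R'}$ is regular. The class of the reduction $\cE_k$ depends only on the class of $E$. This defines the specialization map $\mathrm{sp}\colon K(X_{\bar\kappa})\to K(X_k)$.

\begin{Prop}\label{prop:lift}
Let $(Z_0,\cP_0)$ be a stability condition on $\Db(X_k)$ with full support, such that $Z=Z_0\circ\mathrm{sp}$ factors through $\Kn(X_{\bar\kappa})$. Let $\cP_1(\phi)$ consist of the objects that have a model with reduction in $\cP_0(\phi)$. Then $(Z,\cP_1)$ is a stability condition with full support.
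\end{Prop}

\begin{proof}
Compatibility with shifts and with $Z$ is clear. Hom-vanishing follows from semicontinuity. A norm on $\Kn(X_{\bar\kappa})_\R$ is given by the Euler pairings with finitely many objects. These pairings are preserved by specialization, so the support property holds. It remains to construct HN filtrations.

Let $\cE$ be a model, and replace $R$ by $R'$. Let $A\to\cE_k\to Q$ be the triangle in which $A$ is the first HN factor. Let $\iota$ be the inclusion of the special fibre, and define $\cE'$ by the triangle $\cE'\to\cE\to\iota_*Q$. It is another model of $E$. The triangle $Q[1]\to\iota^*\iota_*Q\to Q$ and the octahedral axiom give a triangle
\begin{equation}\label{eq:Langton}
Q\to\cE'_k\to A,
\end{equation}
and the map $\cE'_k\to\cE_k$ factors through its second arrow. In particular, the mass and $\phi^+$ of the reduction do not increase, and $\phi^-$ does not decrease.

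Iterating gives models $\cdots\to\cE^1\to\cE^0=\cE$, with triangles $A^j\to\cE^j_k\to Q^j$. By the support property, only finitely many phases occur among the HN factors of the $\cE^j_k$. So for large $j$ all $A^j$ have the same phase $\phi$.

The composite $A^{j+1}\to\cE^{j+1}_k\to A^j$ is then injective in $\cP_0(\phi)$. Indeed, by \eqref{eq:Langton}, a nonzero kernel would have a nonzero map to $Q^j\in\cP_0(<\phi)$. Since $\cP_0(\phi)$ has finite length, these composites are isomorphisms for $j\ge j_0$.

Let $\cA$ be the homotopy limit of the $\cE^j$ in the quasi-coherent derived category of $\cX$. The functor $\iota_*\iota^*$ is the cone of multiplication by a uniformizer, so it commutes with products. For every integer $t$, the Milnor sequence therefore gives
\[
H^*(\cA_k(t))=\varprojlim H^*(\cE^j_k(t))=\varprojlim H^*(A^j(t))=H^*(A^{j_0}(t)).
\]
Hence the map $\cA_k\to\cE^{j_0+1}_k\to A^{j_0}$ is an isomorphism.

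The complex $R\Gamma(\cA(t))$ is derived complete, being a limit of perfect complexes over $R$. Its reduction is perfect, so it is perfect by the derived Nakayama lemma. Embed $\cX$ in $\P^N_R$. Beilinson's resolution shows that $\cA$ has bounded coherent cohomology, and so $\cA$ is perfect.

We have found a map $\cA\to\cE^{j_0}$ whose reduction is the first step of the HN filtration. Thus $\cA_{\bar\kappa}\in\cP_1(\phi)$. The reduction of the cone is $Q^{j_0}$. Its phases are smaller than $\phi$, and its mass is at most $m(\cE_k)-|Z_0(A^{j_0})|$. By the support property, $|Z_0|$ has a positive lower bound on semistable objects. So repeating the argument with the cone terminates, and gives an HN filtration of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Put $\epsilon=\epsilon_0/2$. Tensor products and quotients of nef twisted bundles are nef \cite[Section 6.2]{Laz}. Hence $\Lambda^j\Omega_X\langle j\epsilon_0\omega\rangle$ and $\Lambda^jT_X\langle j\epsilon_0\omega\rangle$ are ample. So are $\omega$ and, when $H$ is given, $\epsilon_0\omega-H$.

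Each of the corresponding real divisors is a positive combination of ample line bundles. Spread out $X$, these line bundles, $H$ and generators of $\NS(X)$ over a finitely generated subring $S\subset\C$. After localizing, $S$ is smooth over $\Z$ and all the ampleness statements hold on every fibre.

Choose a point $S\to k=\overline{\mathbb F}_p$ with $p>p_0$, and let $R=W(k)$. Lift \'etale coordinates at this point to algebraically independent elements of $R$. This gives an injective homomorphism $S\to R$. The fields $\bar\kappa$ and $\C$ are algebraically closed and have the cardinality of the continuum, so they are isomorphic over $S$. Thus $X$ is isomorphic to the geometric generic fibre of a smooth projective scheme over $R$, and $\epsilon_0\omega$ controls the special fibre.

Apply Theorem \ref{thm:charp} to the special fibre, and then Proposition \ref{prop:lift}. Intersection numbers are preserved by specialization. So we obtain a stability condition on $X$ with central charge $Z^\Gamma_{\omega,B}$ and full support, and it satisfies \eqref{eq:BG}.

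Suppose that $H$ is given. A closed point $x$ extends to a section over some $R'$, so $\cO_x$ is semistable of phase one. Each of its stable factors has $|Z|\le1$. The semistable reduction of such a factor therefore has finite support, and its central charge is an integer. Hence $\cO_x$ is stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite{Dem}, the divisor $A=2K_X+lL$ is very ample for $l=2+\binom{3n+1}{n}$. So $\Omega_X(2A)$ is globally generated. Since $T_X=\Lambda^{n-1}\Omega_X(-K_X)$, the bundle $T_X(2(n-1)A+K_X)$ is globally generated too.

Put $D=K_X+(n+2)L$. By the cone theorem, $D-L$ is nef. So is $D-K_X$, and hence so is $(l+2)D-A$. It follows that $\Omega_X$ and $T_X$ become nef after twisting by $2n(l+2)D$. Take $C=2n(l+2)/\epsilon$, and apply Theorem \ref{thm:criterion} with $H=L$.
\end{proof}

Corollary \ref{cor:CY} follows with $\alpha_0=(n+2)C$.

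\appendix

\section{Inducing stability conditions up to a small error}\label{app}

Let $X$ be a projective variety over $k$. Let $\Phi\colon\Db(X)\to\Db(\P^n_k)$ be an exact functor, not necessarily $k$-linear, with a left adjoint $\Psi$. We assume that $\Phi$ is t-exact for the standard t-structures and kills no nonzero object.

We use $\sigma_a=(Z_a,\cP)$ on $\P^n$. A nonzero object $E\in\Db(X)$ is called \emph{narrow} if $\Phi E$ has width at most $\frac14$. Fix a map $v\colon K(X)\to\Lambda$ to a lattice of finite rank and a homomorphism $Z\colon\Lambda\to\C$. Put $\delta=\frac1{100}$.

\begin{Thm}\label{thm:induce}
Assume the following.
\begin{itemize}
\item[(i)] For all $G\in\Db(\P^n)$ we have $\phi^-(\Phi\Psi G)\ge\phi^-(G)-\delta$.
\item[(ii)] There is a constant $C'$ such that every narrow $E$ satisfies
\[
|Z(E)-Z_a(\Phi E)|\le\delta\,|Z_a(\Phi E)|\quad\text{and}\quad\|v(E)\|\le C'|Z(E)|.
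\]
\end{itemize}
Then $Z$ is the central charge of a stability condition $\tau$ on $\Db(X)$ with respect to $\Lambda$, whose semistable objects are narrow. If $\Phi E$ is semistable of phase $\phi$, then the HN factors of $E$ with respect to $\tau$ have phases within $\frac1{10}$ of $\phi$.
\end{Thm}

We first construct a family of t-structures that is approximately compatible with $Z$. A single tilt then makes the compatibility exact.

\subsection*{A family of t-structures}
Let $\cV_\phi=\{E:\Phi E\in\cP(\le\phi)\}$, and let $\cU_\phi$ be its left orthogonal.

\begin{Lem}\label{lem:tstr}
Every $E$ fits into a triangle $E'\to E\to E''$ with $E'\in\cU_\phi$ and $E''\in\cV_\phi$. Moreover,
\[
\Phi^{-1}\cP(>\phi)\subset\cU_\phi\subset\Phi^{-1}\cP(>\phi-\delta).
\]
\end{Lem}

\begin{proof}
Put $E_0=E$. Given $E_j$, take the triangle $A_j\to\Phi E_j\to B_j$ with $A_j\in\cP(>\phi)$ and $B_j\in\cP(\le\phi)$. Let $E_{j+1}$ be the cone of the adjoint map $\Psi A_j\to E_j$, and let $A_j'$ be the cone of the unit $A_j\to\Phi\Psi A_j$. The octahedral axiom and (i) give a triangle
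\begin{equation}\label{eq:step}
A'_j\to B_j\to\Phi E_{j+1},\qquad\phi^-(A'_j)\ge\phi^-(A_j)-\delta .
\end{equation}

Choose $\psi\in(\phi-\frac12,\phi-\delta)$ such that $\cP(\psi,\psi+1]$ is noetherian. Let $\cH^0$ denote cohomology in this heart. Since $A_j'\in\cP(>\psi)$, we have surjections
\[
\cH^0(\Phi E_j)\twoheadrightarrow\cH^0(B_j)\twoheadrightarrow\cH^0(\Phi E_{j+1}).
\]
The kernel of the first is $\cH^0(A_j)$. It must vanish for large $j$, which means $A_j\in\cP(>\psi+1)$.

For such $j$, the first map in \eqref{eq:step} is zero. Therefore $B_{j+1}\cong B_j$ and $A_{j+1}\cong A_j'[1]$. In particular, $\phi^-(A_j)\to\infty$.

By Lemma \ref{lem:basic}, there is an integer $N$ with $\cP(\le\phi)\subset\D^{\ge-N}$, and we can fix $j$ with $A_j\in\D^{<-N}$. Let $E''=\tau_{\ge-N}E_j$ be the standard truncation. Then $\Phi E''\cong B_j$, so $E''\in\cV_\phi$.

The fibre $E'$ of $E\to E''$ is an iterated extension of $\Psi A_0,\dots,\Psi A_{j-1}$ and $\tau_{<-N}E_j$. The objects $\Psi A_i$ lie in $\cU_\phi$ by adjunction. The last object does because $\cV_\phi\subset\D^{\ge-N}(X)$. All of them are sent by $\Phi$ into $\cP(>\phi-\delta)$. So $E'\in\cU_\phi$ and $\Phi E'\in\cP(>\phi-\delta)$.

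If $E\in\cU_\phi$, then $E$ is a direct summand of $E'$, which gives the second inclusion. If $\Phi E\in\cP(>\phi)$, then $\Phi E''$ lies in both $\cP(>\phi)$ and $\cP(\le\phi)$. Hence $E''=0$, which gives the first.
\end{proof}

We have $\cU_{\phi+1}=\cU_\phi[1]$, so the $\cU_\phi$ are the aisles of a decreasing family of bounded t-structures. Put $\cQ(s,t]=\cU_s\cap\cV_t$ and $w=2\delta$.

\begin{Lem}\label{lem:sector}
There is a constant $C''$ such that, for $t-s\le\frac34$, every nonzero $E\in\cQ(s,t]$ satisfies
\[
Z(E)\in\R_{>0}\cdot e^{i\pi(s-w,\,t+w)}\quad\text{and}\quad\|v(E)\|\le C''|Z(E)|.
\]
\end{Lem}

\begin{proof}
Divide $(s,t]$ into four equal intervals, and truncate $E$ accordingly. By Lemma \ref{lem:tstr}, each nonzero piece is narrow, and its image under $\Phi$ lies in $\cP(s-\delta,t]$. So (ii) gives both claims for the pieces. They pass to the sum because the sector has angle at most $0.79\pi$.
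\end{proof}

\subsection*{The tilt}
Let $\cB$ be the heart $\cQ(-\frac12,\frac12]$. For $|t|<\frac12$, the pair $\bigl(\cQ(t,\frac12],\cQ(-\frac12,t]\bigr)$ is a torsion pair in $\cB$. Define
\begin{align*}
\cT&=\{E\in\cB:\text{every nonzero quotient of $E$ has }\Im Z>0\},\\
\cF&=\{E\in\cB:\text{every subobject of $E$ has }\Im Z\le0\}.
\end{align*}

\begin{Lem}
The pair $(\cT,\cF)$ is a torsion pair in $\cB$.
\end{Lem}

\begin{proof}
Both classes are closed under extensions, and $\Hom(\cT,\cF)=0$. By Lemma \ref{lem:sector}, we have $\cQ(w,\frac12]\subset\cT$ and $\cQ(-\frac12,-w]\subset\cF$. It therefore suffices to decompose an object $E\in\cQ(-w,w]$.

Consider subobjects $A\subset E$ with $\Im Z(A)\ge0$. We have $A\in\cQ(-\frac12,w]$ and $E/A\in\cQ(-w,\frac12]$. So $Z(A)$ and $Z(E/A)$ both lie in the sector of phases $(-2w,\frac12+w)$, or vanish. Their sum is fixed, so they are bounded. By Lemma \ref{lem:sector}, only finitely many classes $v(A)$ occur.

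Choose $A$ with $\Im Z(A)$ maximal, and among those with $\Re Z(A)$ minimal. Then $E/A\in\cF$, and every quotient of $A$ has $\Im Z\ge0$. In particular, $A$ has no nonzero quotient in $\cQ(-\frac12,-w]$. So $A$ and all its quotients lie in $\cQ(-w,\frac12]$. A nonzero quotient with $\Im Z=0$ would then have $\Re Z>0$, contrary to the choice of $A$. Hence $A\in\cT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:induce}]
Let $\cA=\langle\cF[1],\cT\rangle$ be the tilted heart. We have $\cT\subset\cQ(-w,\frac12]$ and $\cF\subset\cQ(-\frac12,w]$. By Lemma \ref{lem:sector}, the central charge of a nonzero object has phase in $(0,\frac12+w)$ on $\cT$, and in $(\frac12-w,1]$ on $\cF[1]$. So $Z$ is a stability function on $\cA$.

Fix $E\in\cA$, and consider subobjects $A\subset E$ with $\Re Z(A)$ bounded above. Let $A^+\subset E^+$ be the maximal subobjects of $A$ and $E$ that lie in $\cF[1]$. Both $A^+$ and $E^+/A^+$ lie in $\cF[1]$, so $Z(A^+)$ is bounded. The number $Z(A/A^+)$ has phase in $(0,\frac12+w)$ or vanishes, and its real and imaginary parts are bounded above. So it is bounded too.

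By Lemma \ref{lem:sector}, these subobjects have finitely many classes. This excludes infinite chains of subobjects with increasing phases. Applied to kernels, it also excludes infinite chains of quotients with decreasing phases. Hence HN filtrations exist by \cite[Proposition 2.4]{Bri}.

The aisle of $\cA$ lies between $\cU_w$ and $\cU_{-w}$. So $\cA\subset\cQ(-w,1+w]$, and $(\cA\cap\cU_t,\cA\cap\cV_t)$ is a torsion pair in $\cA$ for $w\le t\le1-w$. Nonzero objects of $\cA\cap\cU_t$ have phase larger than $t-w$, and nonzero objects of $\cA\cap\cV_t$ have phase smaller than $t+w$. To see this, truncate at $\frac12$ and apply Lemma \ref{lem:sector}.

Let $E\in\cA$ be semistable of phase $\psi$. Take $t=\psi+w$ and $t=\psi-w$, whenever these lie in $[w,1-w]$. The corresponding subobject and quotient of $E$ must vanish. In all cases we get
\begin{equation}\label{eq:window}
E\in\cQ(\psi-3w,\psi+3w].
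\end{equation}
By Lemma \ref{lem:tstr}, $\Phi E$ has width at most $6w+\delta<\frac14$. So $E$ is narrow, and (ii) gives the support property.

Finally, if $\Phi E\in\cP(\phi)$, then $E\in\cQ(\phi-\delta,\phi]$. The first HN factor of $E$ has a nonzero map to $E$, and $E$ has a nonzero map to its last HN factor. By \eqref{eq:window}, their phases are within $3w+\delta<\frac1{10}$ of $\phi$.
\end{proof}

\begin{thebibliography}{LLPZ26}

\bibitem[AP06]{AP} D.~Abramovich and A.~Polishchuk, \emph{Sheaves of t-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006).

\bibitem[Ara04]{Ara} D.~Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. 121 (2004).

\bibitem[BLM+21]{BLM} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry and P.~Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).

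\bibitem[BMS16]{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016).

\bibitem[BMT14]{BMT} A.~Bayer, E.~Macr\`i and Y.~Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. 23 (2014).

\bibitem[Bri07]{Bri} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[Che26]{Che} Y.~Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.

\bibitem[CF26]{CF} Y.~Cheng and S.~Feyzbakhsh, \emph{Stability conditions on threefolds}, arXiv:2607.04788.

\bibitem[Dem96]{Dem} J.-P.~Demailly, \emph{Effective bounds for very ample line bundles}, Invent. Math. 124 (1996).

\bibitem[Fuj83]{Fuj} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, in Algebraic Geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983.

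\bibitem[Ike21]{Ike} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).

\bibitem[Jan03]{Jan} J.~C.~Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Kol93]{Kol} J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).

\bibitem[Lan75]{Lan} S.~G.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[Li26]{Li} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[LLL+26]{LLL} C.~Li, Zhiyu Liu, Ziqi Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[LLPZ26]{LLPZ} C.~Li, Z.~Liu, A.~Perry and X.~Zhao, \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius}, arXiv:2610.18595.

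\bibitem[Liu21]{Liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021).

\bibitem[O'D14]{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge Univ. Press, 2014.

\bibitem[OAI26]{OAI} OpenAI, \emph{Prescribed large-volume charges on threefolds with trivial canonical bundle}, preprint, 2026, github.com/openai/math.

\bibitem[Pol07]{Pol} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem[Sun08]{Sun} X.~Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. 173 (2008).

\end{thebibliography}

\end{document}
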